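\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\En}{\mathrm{En}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tZ}{\tilde{Z}}

\begin{document}

\title{Surviving Any Constant Number of Failures:\\
A Polylogarithmic Approximation for\\
$k$-Connected Directed Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the $k$-Connected Directed Steiner Tree problem ($k$-DST), one buys edges of an $n$-vertex directed graph so that each of $h$ terminals has $k$ edge-disjoint paths from a root. For $k=2$, Grandoni and Laekhanukit [STOC'17] gave an $O(\log^3h\log\log h\log n)$ approximation in quasi-polynomial time. Their decomposition tool fails for $k\ge3$, and in general graphs no non-trivial approximation was known even for $k=3$.

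We give a $2^{O(k^2)}\log^2h\log n$ approximation for $k$-DST that runs in time $n^{O(k\log^{1+\eps}h)}$. For every constant $k$ we also obtain a polynomial-time $O(h^\eps\log n)$ approximation, and we show that $k$-DST has a randomized polynomial-time polylogarithmic approximation if and only if Directed Steiner Tree does. For $k=2$ our ratio improves on the previous one by a factor $\log h\log\log h$.

We raise the connectivity one unit at a time. Our main structural result embeds an optimal augmentation into a random family of junction trees, which repairs any given minimum cut with probability $2^{-O(k^2)}$. Its proof combines shadow removal, a technique from parameterized algorithms, with cycle contraction.
\end{abstract}

\section{Introduction}

A network that must keep serving its clients after $k-1$ links have failed needs $k$ disjoint routes to each of them. In undirected graphs, the cheapest such network can be approximated within a factor $2$ \cite{J01}. In directed graphs with Steiner vertices, it has not been known how to handle even two failures. This paper studies the single-source problem.

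\begin{definition}
An instance of $k$-Connected Directed Steiner Tree ($k$-DST) consists of an $n$-vertex directed graph $G=(V,E)$ with non-negative edge costs $c$, a root $r$, and a set $S\subseteq V-r$ of $h$ terminals. We seek a cheapest subgraph that contains $k$ edge-disjoint $r,t$-paths for every $t\in S$.
\end{definition}

The case $k=1$ is Directed Steiner Tree (DST). Buying a min-cost flow for each terminal gives a trivial $h$ approximation for every $k$. Feldman, Kortsarz and Nutov \cite{FKN12} asked for a better one. Grandoni and Laekhanukit \cite{GL17} answered the question for $k=2$: for $D\in[\log_2h]$ they achieve the ratio $O(D^3\log D\cdot h^{2/D}\log n)$ in time $n^{O(D)}$. They start from the fact that a feasible solution contains two \emph{divergent} Steiner trees \cite{GT16}, whose analogue for $k\geq3$ is false \cite{H95,BK11}. To our knowledge their ratio is still the best for $k=2$, and the case $k\ge3$ has remained open; see \cite{LCLZ22}.

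\subsection{Our Results and Techniques}

\begin{theorem}\label{thm:main}
For every $k\ge1$ there are randomized algorithms for $k$-DST that achieve, with high probability,
\begin{enumerate}
\item[(i)] the ratio $2^{O(k^2)}\log^2h\log n$ in time $n^{O(k\log^{1+\eps}h)}$, for any constant $\eps>0$;
\item[(ii)] the ratio $2^{O(k^2)}D^2h^{1/D}\log h\log\log h\log n$ in time $n^{O(kD)}$, for any $D\in[\log_2h]$.
\end{enumerate}
\end{theorem}

For constant $k$, part (ii) gives an $O(h^\eps\log n)$ approximation in polynomial time. For $k=2$ it is never worse than the bound of \cite{GL17}, because $\log h\log\log h=O(Dh^{1/D}\log D)$ for $D\geq2$. Part (i) saves a factor $\log h\log\log h$ over the best ratio in \cite{GL17}.

The same method transfers any algorithm for DST to $k$-DST.

\begin{theorem}\label{thm:blackbox}
Suppose that DST on $N$-vertex graphs has a polynomial-time $\alpha(N)$ approximation, with $\alpha$ non-decreasing. Then $k$-DST has a randomized $2^{O(k^2)}\alpha(n^{O(k)})\log h\log\log h\log^2n$ approximation that runs in time $n^{O(k)}$.
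\end{theorem}

Conversely, DST reduces to $k$-DST by adding $k-1$ free edges from the root to each terminal. Standard reductions extend our results to two related problems.

\begin{corollary}\label{cor:variants}
The same guarantees hold for $k$-DST with internally vertex-disjoint paths, and for $k$-Connected Directed Steiner Subgraph ($k$-DSS), which requires $k$ edge-disjoint paths for every ordered pair of terminals.
\end{corollary}

We now outline the proof. Suppose that we own a subgraph $H_0$ giving connectivity $\ell<k$. There are only $n^{O(k)}$ pairs $(t,F)$ in which a set $F$ of $\ell$ edges cuts the terminal $t$ from $r$ in $H_0$. To repair such a pair, it suffices to walk backwards from $t$, without using $F$, until we reach a vertex that $F$ does not cut off. So one needs a single safe exit from the region behind $F$, rather than a whole path to the root.

An optimal solution provides such a walk for each pair. The difficulty is to make the walks share edges in a tree-like way. We give one random rule, independent of $(t,F)$, that says which edge to take next. It must avoid both $F$ and the dead ends that $F$ creates. We deal with dead ends by \emph{shadow removal}, due to Marx and Razgon \cite{MR14} and extended to directed graphs by Chitnis, Hajiaghayi and Marx \cite{CHM13}. As in the undirected work of Chu et al.\ \cite{CLL26}, the shadows are sampled through a random coloring. Submodularity then identifies an edge that is safe unless an exit is already within reach. Cycles are contracted as in Edmonds' branching algorithm \cite{E67}.

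Next we cut the resulting structure, at $O(\log h)$ scales, into \emph{junction trees} (see \cite{CEGS11}, and \cite{CJ24} for a separator-based construction in planar graphs). The part of a junction tree on the root side reduces to shortest paths. The part on the terminal side is an ordinary directed tree in a graph of size $n^{O(k)}$. An LP selects both parts, and we round them together by the bucketing method of \cite{CEGS11}. Bucketing normally loses a logarithm. We adapt the bound on bad edges from \cite{GL17} to show that $O(k^2+\log\log h)$ buckets suffice.

\subsection{Related Work}

DST has a polynomial-time $O(h^\eps)$ approximation \cite{Z97,CCC99}. Grandoni, Laekhanukit and Li \cite{GLL19}, and then Ghuge and Nagarajan \cite{GN20}, obtained the ratio $O(\log^2h/\log\log h)$ in quasi-polynomial time. This is optimal under the Projection Game Conjecture and the assumption $\mathrm{NP}\not\subseteq\bigcap_{\eps>0}\mathrm{ZPTIME}(2^{n^\eps})$ \cite{HK03,GLL19}.

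When $k$ is unbounded, $k$-DST is as hard as Label Cover \cite{CLNV14}. Liao, Chen, Laekhanukit and Zhang \cite{LCLZ22} proved polynomial-time hardness factors $\Omega(2^{k/2}/k)$ and $\Omega(h/\log h)$, assuming $\mathrm{NP}\ne\mathrm{ZPP}$. Earlier algorithms for $k\ge3$ apply to restricted inputs: shallow instances \cite{L16}, quasi-bipartite graphs \cite{CLWZ20}, and graphs with few Steiner vertices whose terminals are sinks \cite{CKN24}.

\paragraph{Notation.}
The edge $uv$ has tail $u$ and head $v$. Arborescences are directed away from their root. Costs are integers, and running times omit factors polynomial in their bit length. We write $\opt$ for the optimal cost. We may assume $\opt>0$, $h\ge4$ and $k\le\log_2h$, since otherwise the trivial algorithm suffices. Among parallel edges we keep the $k$ cheapest, so $|E|\le kn^2$.

\section{Embedding into Junction Trees}\label{sec:embedding}

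Fix $0\le\ell<k$ and a spanning subgraph $H_0$ that has $\ell$ edge-disjoint paths from $r$ to every terminal. Its edges are already paid for, so we set their cost to zero. Our task is to raise the connectivity to $\ell+1$. Let $H$ be the union of $H_0$ and an optimal solution; then $c(H)\le\opt$. The graph $H$ is used only in the analysis.

For $X\subseteq V-r$, let $\delta_0(X)$ and $\delta_H(X)$ be the sets of edges of $H_0$ and of $H$ that enter $X$. Let $d_0(X)$ and $d_H(X)$ be their sizes. Both functions are submodular. More precisely,
\begin{equation}\label{eq:sub}
d_0(X)+d_0(Y)=d_0(X\cap Y)+d_0(X\cup Y)+e_0(X,Y),
\end{equation}
where $e_0(X,Y)$ counts the edges of $H_0$ between $X-Y$ and $Y-X$, in either direction.

\subsection{Demands and Junction Trees}

Let $F$ be a set of at most $\ell$ edges, and let $Z$ be the set of vertices not reachable from $r$ in $H_0-F$. If $Z$ contains a terminal, we call it a \emph{demand set}. In that case $F=\delta_0(Z)$ and $|F|=\ell$, and we write $F=F_Z$. Let $\cZ$ be the family of demand sets. A \emph{demand} is a pair $(t,Z)$ with $Z\in\cZ$ and $t\in S\cap Z$. The set $\cD$ of demands has size $n^{O(k)}$.

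A graph $H_1\supseteq H_0$ \emph{satisfies} $(t,Z)$ if $H_1-F_Z$ has an $r,t$-path. By Menger's theorem, $H_1$ gives connectivity $\ell+1$ if and only if it satisfies all demands.

For $A\subseteq V$, let $\cZ(A)=\{Z\in\cZ:A\subseteq Z\}$. If $r\notin A$, let $\rho(A)$ be the minimum of $d_0(Y)$ over $A\subseteq Y\subseteq V-r$, and call the minimizers \emph{tight for $A$}. They are closed under union and intersection.

\begin{lemma}\label{lem:lanes}
Let $Z\in\cZ(A)$ and let $Y$ be tight for $A$. Then $Y\cap Z$ is tight for $A$. Hence any $\rho(A)$ edge-disjoint $r,A$-paths in $H_0$ use all the edges of $\delta_0(Y)$ and of $\delta_0(Y\cap Z)$, and each path enters each of these two sets once and never leaves it.
\end{lemma}
\begin{proof}
The set $Y\cup Z$ contains a terminal, so $d_0(Y\cup Z)\ge\ell=d_0(Z)$. By \eqref{eq:sub}, $d_0(Y\cap Z)\le d_0(Y)$.
\end{proof}

\begin{lemma}\label{lem:rep}
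For every $A\subseteq V$ one can find a set $A'$ with $|A'|\le k$ and $\cZ(A')=\cZ(A)$.
\end{lemma}
\begin{proof}
If $\cZ(A)=\emptyset$, take $A'=\{r\}$. Otherwise $\rho(A)\le\ell$. Let $Y$ be the minimal tight set for $A$, and let $A'$ be the set of heads of $\delta_0(Y)$. If $A\subseteq Z$, then $A'\subseteq Y\subseteq Z$ by Lemma~\ref{lem:lanes}. If $A'\subseteq Z$, then every $r,A$-path of $H_0$ visits $Z$ and so uses $F_Z$. Thus $A\subseteq Z$.
\end{proof}

Let $G_A$ be obtained from $G$ by deleting $F_Z$ for every $Z\in\cZ(A)$.

\begin{definition}
A \emph{junction} is a tuple $\theta=(z,A,A',X)$, where $z\in V$, the sets $A,A',X\subseteq V$ have size at most $k$, and every $x\in X$ reaches $z$ in $G_A$.
\begin{itemize}
\item Its \emph{scope} is $\cZ_\theta=\cZ(A)-\cZ(A')$.
\item Its \emph{stem}, of cost $c_\theta$, is the union of fixed shortest $x,z$-paths in $G_A$ for $x\in X$.
\item Its \emph{links} are fixed shortest $u,w$-paths in $G_A$, one for each pair $u,w$ that has such a path.
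\end{itemize}
A link $P$ \emph{feeds} $Z\in\cZ_\theta$ if the union of $H_0$, the stem and $P$ has an $r,z$-path avoiding $F_Z$.

A \emph{$z$-tree} is an arborescence with a homomorphism to $G$ that maps its root to $z$. Its cost counts edges with multiplicity. It \emph{serves} $(t,Z)$ if one of its root paths is mapped to a $z,t$-walk inside $Z$. It is \emph{small} if at most $h$ of its vertices are mapped to terminals.

A \emph{junction tree} consists of a junction with its stem, some of its links, and a small $z$-tree.
\end{definition}

There are $n^{O(k)}$ junctions, and they can be listed without knowing $H$. A walk inside $Z$ avoids $F_Z$. So a demand $(t,Z)$ is satisfied once we buy a stem, a link that feeds $Z$, and a $z$-tree that serves $(t,Z)$. The rest of this section proves the following theorem, in which
\[
p=3^{-3k^2}2^{-k}/k,\qquad L=\lfloor\log_2h\rfloor+1 .
\]

\begin{theorem}[Embedding Theorem]\label{thm:embed}
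There is a random collection of at most $3khL$ junction trees with the following properties.
\begin{enumerate}
\item \emph{(cost)} Their total cost is always $O(k^4L)\cdot\opt$.
\item \emph{(coverage)} For each demand $(t,Z)$, with probability at least $p$, one of them both feeds $Z$ and serves $(t,Z)$.
\item \emph{(few misses)} For each $Z\in\cZ$, there are always at most $3k^2L$ of them that have $Z$ in their scope and do not feed it.
\end{enumerate}
\end{theorem}

\subsection{Covering the Dead Ends}

Call a nonempty set $Y\subseteq V-r$ \emph{closed} if $d_H(Y)\le\ell$ and $d_H(Y')>d_H(Y)$ whenever $Y\subsetneq Y'\subseteq V-r$. These sets correspond to important separators. Suppose that a nonempty set $A$ has a superset with $d_H\le\ell$. Let $\cl(A)$ be the largest superset of $A$ in $V-r$ that minimizes $d_H$. By submodularity, $\cl(A)$ is well defined, is closed, and lies in every closed superset of $A$. Consequently, a nonempty intersection of closed sets is closed. Also, a strictly increasing chain of closed sets has at most $k$ members, because $d_H$ increases along it.

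Color each edge of $H$ red, green or white, uniformly and independently. Let $\Sigma_0$ be the union of the closed sets $Y$ for which all of $\delta_H(Y)$ is red. For each closed $Y\not\subseteq\Sigma_0$, fix an edge $b(Y)\in\delta_H(Y)$ that is green if possible and white otherwise.

For $v\in\Sigma_0$, let $\En(v)$ be the set of edges in $\delta_H(\Sigma_0)$ whose head reaches $v$ in $H[\Sigma_0]$. Put
\[
\Sigma=\{v\in\Sigma_0:|\En(v)|\le\ell\}.
\]
The set $\En$ can only grow along an edge inside $\Sigma_0$, so no edge goes from $\Sigma_0-\Sigma$ to $\Sigma$. Vertices outside $\Sigma$ are called \emph{solid}. The root and the terminals lie in no closed set, so they are solid.

We analyze the coloring for cuts that have been pushed towards the root. Say that $F'$ \emph{shields} $F$ if every walk from $r$ in $H$ that uses an edge of $F$ also uses an edge of $F'$. This relation is transitive. Call $Z\in\cZ$ \emph{extreme} if $F_Z$ is the only set of at most $\ell$ edges that shields $F_Z$.

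\begin{lemma}\label{lem:push}
For every $Z\in\cZ$ there is an extreme demand set $Z'\supseteq Z$ such that $F_{Z'}$ shields $F_Z$.
\end{lemma}
\begin{proof}
A set of at most $\ell$ edges that shields $F_Z$ cuts $Z$ from $r$ in $H_0$. Hence it equals $F_{Z'}$ for a demand set $Z'\supseteq Z$. Choose such a $Z'$ that is maximal. The same observation applied to $Z'$, together with transitivity, shows that $Z'$ is extreme.
\end{proof}

Fix an extreme $Z$ and let $F=F_Z$. Let $W$ be the set of vertices not reachable from $r$ in $H-F$; these are the dead ends. Call an edge \emph{inner} if its head is in $Z$ and it is not in $F$, and \emph{outer} if its head is not in $Z$. Call a closed set $Y\not\subseteq W$ \emph{critical} if $\delta_H(Y)=\delta_0(Y)$ and $d_0(Y\cap Z)=d_0(Y)$.

\begin{lemma}\label{lem:color}
With probability at least $3^{-3k^2}$, both of the following hold.
\begin{enumerate}
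\item[(a)] No edge of $F$ has its tail in $\Sigma_0$, and $W\subseteq\Sigma$.
\item[(b)] The edge $b(Y)$ is inner for every critical $Y\not\subseteq\Sigma_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first note that for every $Y\subseteq V-r$,
\begin{equation}\label{eq:push}
\text{if at least $d_H(Y)$ edges of $F$ have their head in $Y$, then $Y\subseteq W$.}
\end{equation}
Indeed, replacing those edges by $\delta_H(Y)$ gives a set of at most $\ell$ edges that shields $F$. This set must be $F$, so $\delta_H(Y)\subseteq F$.

Two consequences follow. First, if $W\neq\emptyset$, then $\delta_H(W)\subseteq F$ and \eqref{eq:push} applies to $\cl(W)$. So $W$ is closed. Second, every critical $Y$ is entered by an inner edge. Otherwise $\delta_0(Y\cap Z)\subseteq F$, and this set has $d_H(Y)$ edges, so \eqref{eq:push} would give $Y\subseteq W$.

By \eqref{eq:sub}, the condition $d_0(Y\cap Z)=d_0(Y)$ is equivalent to
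\begin{equation}\label{eq:crit}
d_0(Y\cup Z)=\ell\quad\text{and}\quad e_0(Y,Z)=0 .
\end{equation}
If $Y$ and $Y'$ satisfy \eqref{eq:crit}, so does $Y\cap Y'$. The first equation holds because the tight sets for $Z$ are closed under intersection. The second holds because an edge counted by $e_0(Y\cap Y',Z)$ is counted by $e_0(Y,Z)$ or by $e_0(Y',Z)$. Thus the critical sets containing a fixed vertex outside $W$ are closed under intersection.

We now construct three edge sets $O,N,M$, each of size at most $\ell k$.

\emph{The set $O$.} Let $O$ consist of all outer edges that enter a critical set. Fix $\ell$ edge-disjoint paths of $H_0$ from $r$ to a terminal in $Z$. Each uses exactly one edge $f\in F$; call that path $P_f$. Let an outer edge $e$ enter a critical set $Y$. As $e_0(Y,Z)=0$, the edge $e$ enters $Y\cup Z$. As $d_0(Y\cup Z)=\ell$, it lies on some $P_f$ before $f$, and $P_f$ stays in $Y\cup Z$ after $e$.

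Let $A_e$ be the vertex set of $P_f$ from the head of $e$ to the tail of $f$. Then $A_e\subseteq Y$, and in particular $Y$ contains the tail of $f$. Moreover, $\cl(A_e)\subseteq Y$ does not contain the tail of $e$. So for fixed $f$, the sets $\cl(A_e)$ strictly increase as $e$ moves towards $r$. Hence $|O|\le\ell k$.

\emph{The sets $N$ and $M$.} Consider a family of closed sets that share a vertex and are closed under intersection, and suppose that each is entered by an edge of a set $E'$. Then at most $k$ edges of $E'$ suffice to enter all of them. To see this, repeatedly intersect the members not yet entered, and pick an edge of $E'$ that enters the intersection. The members that remain contain the tail of this edge. So the successive intersections form a strictly increasing chain of closed sets.

For each $f\in F$, the tail of $f$ lies outside $Z$ and hence outside $W$. Apply the observation to the critical sets containing this tail, with $E'$ the inner edges. Let $N$ be the union of the resulting sets over all $f$. Apply it also to all closed sets containing the tail, with $E'=E(H)-F$, and let $M$ be the union over all $f$.

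The sets $F,N,O$ are pairwise disjoint, and $M\cap F=\emptyset$. Consider the event that $F$ is red, $N$ is green, and $(O\cup M)-N$ is white. It prescribes the colors of at most $\ell+3\ell k\le3k^2$ edges. We check that it implies (a) and (b).

Every closed set containing a tail of $F$ is entered by a non-red edge of $M$. So no tail of $F$ lies in $\Sigma_0$. The set $W$ is empty or closed with a red boundary, so $W\subseteq\Sigma_0$. No edge enters $W$ from $\Sigma_0$, so $\En(v)\subseteq F$ for $v\in W$. This proves (a).

For (b), the edge $b(Y)$ is not red, so it is not in $F$. If no outer edge enters $Y$, we are done. Otherwise $Y$ contains a tail of $F$, so a green edge of $N$ enters $Y$. Then $b(Y)$ is green, whereas all outer edges entering $Y$ are white.
\end{proof}

\subsection{The Backward Search}\label{sec:search}

\paragraph{The rule.}
Let $X\not\ni r$ be a nonempty set of solid vertices. Let $\hat X$ consist of $X$ and the vertices of $\Sigma$ that reach $X$ in $H[\Sigma\cup X]$. Every edge of $\delta_H(\hat X)$ has a solid tail. Fix $\rho(\hat X)$ edge-disjoint $r,\hat X$-paths in $H_0$, each stopping at its first vertex in $\hat X$. Let $I(X)$ be the set of their last edges. Fix a list of $\min\{k,|I(X)|\}$ of these edges, called the \emph{candidates} of $X$.

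The \emph{default} of $X$ is an edge of $\delta_H(\hat X)$, given by the first case that applies.
\begin{enumerate}
\item If some edge of $\delta_H(\hat X)$ has its tail in $\Sigma_0$, take such an edge.
\item If $\delta_H(\hat X)\ne I(X)$, take an edge outside $I(X)$.
\item If $|I(X)|>\ell$, take any edge.
\item Otherwise let $Y=\cl(\hat X)$, and take the last edge of the fixed path through $b(Y)$.
\end{enumerate}
Case 4 is well defined. There we have $d_H(Y)\le d_H(\hat X)=\rho(\hat X)\le d_0(Y)$. So $\delta_H(Y)=\delta_0(Y)$, the set $Y$ is tight for $\hat X$, and every edge entering $Y$ lies on one of the paths. Furthermore $X\not\subseteq\Sigma_0$, so $b(Y)$ exists. Otherwise, as case 1 fails, every $v\in X$ would have $\En(v)\subseteq I(X)$ and would not be solid.

Now \emph{block} each edge of $H$ with probability $1/2$, and give each set $X$ a uniform index $i_X\in[k]$, all independently. Let $\sigma(X)$ be the $i_X$-th candidate of $X$ if it exists and is not blocked. Otherwise let $\sigma(X)$ be the default.

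\paragraph{The unfolded graph.}
We define a graph $\Gamma$ with a homomorphism $\psi$ to $H$. Its vertices are the solid vertices and the \emph{pairs} $(v,e)$ with $v\in\Sigma$ and $e\in\En(v)$, where $\psi(v,e)=v$. It has three kinds of edges.
\begin{itemize}
\item Edges of $H$ between solid vertices are kept.
\item For each $e=uv\in\delta_H(\Sigma)$ there is an arborescence $T_e$ rooted at $u$. It starts with the edge from $u$ to $(v,e)$, and spans all pairs $(w,e)$ by copies of edges of $H[\Sigma]$.
\item For each edge $wv$ of $H$ from $\Sigma$ to a solid vertex, and each $e\in\En(w)$, there is an edge from $(w,e)$ to $v$.
\end{itemize}
Each edge of $H$ has at most $k$ copies, so $c(\Gamma)\le k\cdot\opt$. Each pair has exactly one entering edge. We write $\tZ=\psi^{-1}(Z)$.

\paragraph{Clusters and pointers.}
We build a laminar family of strongly connected vertex sets of $\Gamma-r$, called \emph{clusters}. Each cluster $C$ has an entering edge $\pi(C)$, its \emph{pointer}. To follow a pointer means to move to its tail.

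If $C$ is a single pair, then $\pi(C)$ is its entering edge. Otherwise $C$ has a nonempty set $X$ of solid vertices; let $e=\sigma(X)$. If the head of $e$ is in $X$, set $\pi(C)=e$. If not, let $\pi(C)$ be a fixed edge from a pair of $T_e$ to $X$. This edge enters $C$: if $C$ contained a pair of $T_e$, strong connectivity would put the tail of $e$ in $X$.

We start with the singletons. Whenever the pointers of some maximal clusters form a cycle, we add their union as a new cluster and call them its \emph{children}. Distinct cycles are disjoint, and contracting one leaves the others intact. So the final family does not depend on the order of contractions. In particular, the clusters inside a set $Q$ are found by contracting inside $Q$ only.

\paragraph{Routes.}
For $Q\subseteq V(\Gamma)-r$, the \emph{$Q$-nodes} are the maximal clusters contained in $Q$. They partition $Q$, and their pointers form no cycle. The \emph{$Q$-route} of $v\in Q$ starts at the node of $v$ and follows pointers until it leaves $Q$. Let $\out(v,Q)$ be its last pointer, and say that the route \emph{ends at} the tail of this edge. Let $\reg(v,Q)$ be the union of the nodes on the route.

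\begin{lemma}\label{lem:route}
Let $v\in Q\subseteq Q'$, and let the $Q$-route of $v$ end at $u$.
\begin{enumerate}
\item[(a)] If $u\notin Q'$, then the $Q$-route and the $Q'$-route of $v$ coincide.
\item[(b)] If $u\in Q'$, then $\reg(v,Q)\cup\{u\}\subseteq\reg(v,Q')$, and hence $\out(u,Q')=\out(v,Q')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $Q$-node $C$ lies in a $Q'$-node $C'$. If $C\ne C'$, the tail of $\pi(C)$ is in the parent of $C$ and hence in $C'$. So the $Q$-route can leave $C'$ only if $C'$ is itself a $Q$-node, and only along $\pi(C')$. Both claims follow.
\end{proof}

The \emph{search from $v$} is defined as follows. Let $Q_1=\{v\}$. Given $Q_j\not\ni r$, let $g_j=\out(v,Q_j)$, and obtain $Q_{j+1}$ by adding (\emph{visiting}) the tail of $g_j$. It has three properties.
\begin{enumerate}
\item[(S1)] Every vertex of $Q_j$ reaches $v$ along the edges $g_1,\dots,g_{j-1}$.
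\item[(S2)] For $Q\ni v$, the edge $\out(v,Q)$ is the first $g_j$ with its tail outside $Q$. For this $j$ we have $Q_j\subseteq\reg(v,Q)$.
\item[(S3)] If a cluster $C\subseteq Q_j$ contains the vertex visited last, and the tail of $\pi(C)$ is outside $Q_j$, then $g_j=\pi(C)$.
\end{enumerate}
The first holds because the head of $g_j$ is in $Q_j$. The other two follow from Lemma~\ref{lem:route}; in (S3), note that $C$ must be a $Q_j$-node.

\begin{lemma}\label{lem:exit}
For every demand $(t,Z)$, with probability at least $p$ we have $\psi(\out(t,\tZ))\notin F_Z$.
\end{lemma}
\begin{proof}
Take $Z'\supseteq Z$ from Lemma~\ref{lem:push} and let $F=F_{Z'}$. Fix a coloring that satisfies Lemma~\ref{lem:color} for $Z'$, and condition on all edges of $F$ being blocked. Together these events have probability at least $3^{-3k^2}2^{-(k-1)}$. Call $X$ \emph{lucky} if one of its candidates has its head outside $Z'$.

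\emph{If $X$ is not lucky, then $\sigma(X)\notin F$.} An unblocked candidate is not in $F$, so consider the default $e$. There are no $\ell+1$ edge-disjoint $r,Z'$-paths in $H_0$. Hence $|I(X)|\le\ell$, which excludes case 3, and the set $A$ of heads of $I(X)$ lies in $Z'$. Also $\rho(A)=\rho(\hat X)$, so every set that is tight for $\hat X$ is tight for $A$.
\begin{itemize}
\item In case 1, $e\notin F$ by Lemma~\ref{lem:color}(a).
\item In case 2, let $Y$ be tight for $\hat X$. If $e\in F$, then $e$ enters $Y\cap Z'$, so by Lemma~\ref{lem:lanes} it lies on one of the fixed paths. Its head is in $\hat X$, so $e\in I(X)$, a contradiction.
\item In case 4, the set $Y=\cl(\hat X)$ is not contained in $\Sigma_0\supseteq W$, and it is critical by Lemma~\ref{lem:lanes}. So $b(Y)$ is inner. The path through $b(Y)$ stays in $Y\cap Z'$ after this edge, so $e\notin F$.
\end{itemize}

Run the search from $t$ until it leaves $\psi^{-1}(Z')$. Reveal an index, and whether a candidate is blocked, only when the pointer of a new cluster is needed. Call the run \emph{clean} if no revealed value $\sigma(X)$ is in $F$.

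\emph{The run is clean with probability at least $1/(2k)$.} If it meets no lucky set, it is clean. Otherwise consider the first cluster $C$ whose solid part $X$ is lucky. Let $e$ be a candidate of $X$ with its head outside $Z'$. All candidates examined so far have their heads in $Z'$, so neither $i_X$ nor the status of $e$ has been revealed. Thus $\sigma(X)=e$ with probability at least $1/(2k)$. Suppose that this happens. Then $e\notin F$, and since $X\subseteq Z'$, the head of $e$ is in $\Sigma$.

When the search visits a pair whose parent is unvisited, no new cluster with solid vertices forms, and by (S3) the parent is visited next. So when $C$ forms, all visited pairs have visited parents. The top pair of $T_e$ is outside $\psi^{-1}(Z')$ and hence unvisited. Therefore no pair of $T_e$ has been visited. The new cluster $C$ contains the vertex visited last, so by (S3) the search takes $\pi(C)$ and then climbs $T_e$. It leaves $\psi^{-1}(Z')$ before anything else is revealed, and the run is clean.

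\emph{A clean run uses no copy of an edge of $F_Z$.} Solid vertices are reachable from $r$ in $H-F$, and no edge with its tail in $\Sigma$ belongs to $F$. Every visited pair lies in some $T_e$ where $e$ is a revealed value of $\sigma$, so its image is also reachable in $H-F$. The image of each edge of the run is a revealed value of $\sigma$ or has its tail in $\Sigma$. So it is not in $F$, and its tail is reachable in $H-F$. Since $F$ shields $F_Z$, it is not in $F_Z$.

Finally, $Z\subseteq Z'$, so by (S2) the edge $\out(t,\tZ)$ belongs to the run.
\end{proof}

\subsection{Choosing the Junctions}

Let $U\ni r$ be a set of vertices of $\Gamma$, called \emph{hubs}, and write $\overline U=V(\Gamma)-U$. The \emph{pieces} of $U$ are the classes of vertices $v\in\overline U$ with the same edge $\out(v,\overline U)$. A piece is a union of nodes whose pointers form a tree. Adding hubs inside a piece subdivides it and does not affect other pieces.

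\begin{lemma}\label{lem:hubs}
Let $K$ be a piece with $m\ge1$ terminals. One can add at most three hubs in $K$ so that every new piece inside $K$ has at most $m/2$ terminals.
\end{lemma}
\begin{proof}
Call a cluster $C\subseteq K$ \emph{central} if every piece of $U\cup C$ inside $K$ has at most $m/2$ terminals. A central cluster exists: take a deepest node in the tree of $K$ whose subtree has more than $m/2$ terminals. Let $C$ be a minimal central cluster. If it is a single vertex, make it a hub.

Otherwise define the \emph{weight} of a child $C'$ of $C$ as the number of terminals that lie in $C'$ or whose $\overline{U\cup C}$-route ends in $C'$. The weights sum to at most $m$. Passing from $U\cup C$ to $U\cup C'$ merges the other children, and the pieces ending in them, into one piece. No other piece changes. So a child of weight above $m/2$ would be central, and hence every weight is at most $m/2$.

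Cut the cycle of children into at most three arcs of weight at most $m/2$: list the children in cyclic order, and take a weighted median and its two sides. Put one hub in the last child of each arc, in the direction in which pointers are followed. Pointers of proper subclusters of that child stay inside it. So every route that reaches an arc now ends at the hub of that arc. The pieces of $U\cup C$ that do not end in $C$ are unchanged.
\end{proof}

The next lemma replaces part of a search by a stem and links. This is what keeps the cost of the root side independent of $n$.

\begin{lemma}\label{lem:links}
Consider the search from a vertex $v$ of $\Gamma$. Let $z=\psi(v)$ and $A_j=\psi(Q_j)$. Suppose that $\rho(A_{j_1})=\rho(A_{j_2})\le\ell$ with $j_1\le j_2$, and let $\kappa$ be the total cost of $g_1,\dots,g_{j_2}$. Then there are a junction at $z$ with scope $\cZ(A_{j_1})-\cZ(A_{j_2+1})$, and a set of its links, with the following properties. The stem and the links cost $O(k^2)\kappa$. Every $Z$ in the scope with $\psi(\out(v,\tZ))\notin F_Z$ is fed by one of the links.
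\end{lemma}
\begin{proof}
We identify the edges $g_j$ with their images. Let $A=A_{j_1}$, and let $Y$ be the maximal tight set for $A$. A tight set for $A_{j_2}$ is tight for $A$, so $A_{j_2}\subseteq Y$. Fix $\rho(A)$ edge-disjoint $r,A$-paths in $H_0$, and let $X$ be the set of their last vertices. Call their parts inside $Y$ the \emph{lanes}. By Lemma~\ref{lem:lanes}, each $Z\in\cZ(A)$ meets each lane in a final segment.

The junction consists of $z$, the sets that Lemma~\ref{lem:rep} gives for $A$ and $A_{j_2+1}$, and $X$. Edges with both ends in $A$ belong to $G_A$. So by (S1) this is a junction, and its stem costs at most $k\kappa$.

Let $B$ consist of the edges of $H_0\cup\{g_1,\dots,g_{j_2}\}$ that have their head in $Y$ and lie on none of the fixed paths. Then $c(B)\le\kappa$. Also $B\subseteq G_A$: for $Z\in\cZ(A)$, an edge of $F_Z$ with its head in $Y$ enters $Y\cap Z$ and so lies on a fixed path. The \emph{source lanes} are the lanes and the single vertex $\mathrm{tail}(g_{j_2})$. The \emph{target lanes} are the lanes and the single vertex $z$.

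Let $Z$ be as in the statement. We claim that $B$ has a path from a vertex $u\notin Z$ on a source lane to a vertex $w\in Z$ on a target lane. By (S2), $\out(v,\tZ)=g_j$ with $j_1\le j\le j_2$. This edge enters $Z$ and is not in $F_Z$, so it is not in $H_0$. By (S1) it extends to a walk to $z$ whose later vertices lie in $A_j\subseteq Y\cap Z$. Stop at the first of these later vertices that is on a target lane, and call it $w$. The walk up to $w$ lies in $B$.

If $j=j_2$, this proves the claim. Otherwise the tail of $g_j$ is in $Y-Z$, so $H_0$ has a path to it from $r$ that avoids $Z$. The last entry of this path into $Y$ is at a lane vertex. Let $u$ be its last lane vertex. The part from $u$ on lies in $B$, and the claim follows.

Now fix a source lane and a target lane, and consider the pairs $(u,w)$ on them that are joined by a path in $B$. Say that $(u',w')$ dominates $(u,w)$ if $u'$ is no later than $u$ and $w'$ is no earlier than $w$. Choose a path in $B$ for each pair that is maximal in this order. These paths are vertex-disjoint. If two of them met, the earlier source would reach the later target, and that pair would dominate both. So the paths cost at most $\kappa$ in total, and so do the links with the same endpoints. Take these links for each of the at most $k^2$ choices of two lanes.

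By the claim and domination, one of the chosen links goes from some $u\notin Z$ to some $w\in Z$ on a target lane. The root reaches $u$ in $H_0-F_Z$. Either $w=z$, or the lane of $w$ continues inside $Z$ to $X$. The link and the stem lie in $G_A$ and so avoid $F_Z$. Hence this link feeds $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Let $U_0=\{r\}$. Obtain $U_i$ from $U_{i-1}$ by applying Lemma~\ref{lem:hubs} to every piece that contains a terminal. Then $S\subseteq U_L$, and each level adds at most $3h$ hubs. For a piece $K$, let $c(K)$ be the cost of the edges of $\Gamma$ with their head in $K$.

Consider a hub $v\in U_i-U_{i-1}$, lying in the piece $K$ of $U_{i-1}$. For every $\overline{U_i}$-node $C$ whose route ends at $v$, take $\pi(C)$ and a spanning arborescence of $\Gamma[C]$ rooted at the head of $\pi(C)$. Together with $v$, these form an arborescence $T^v$. Its path to a vertex $u\neq v$ lies in $\reg(u,\overline{U_i})\cup\{v\}$. By Lemma~\ref{lem:route}(b), $T^v$ lies in $K$, so it costs at most $c(K)$. It is a small $\psi(v)$-tree, since terminals are solid.

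Run the search from $v$ up to $g_q=\out(v,\overline{U_{i-1}})$. By (S2), all of $g_1,\dots,g_q$ have their heads in $K$. The value $\rho(A_j)$ is non-decreasing in $j$. So there are at most $k$ maximal intervals $[j_1,j_2]\subseteq[1,q]$ on which it is constant and at most $\ell$. For each such interval, form a junction tree from the output of Lemma~\ref{lem:links} and $T^v$. This gives at most $3khL$ junction trees.

\emph{Cost.} A piece $K$ yields at most $3k$ junction trees, each of cost $O(k^2)c(K)$. The pieces of one level are disjoint, and $c(\Gamma)\le k\cdot\opt$.

\emph{Few misses.} For a given hub, $Z$ is in the scope of at most one of its junction trees. If that one does not feed $Z$, then by Lemma~\ref{lem:links} a copy of an edge of $F_Z$ has its head in $K$. There are at most $k^2$ such copies, and each accounts for at most three hubs per level.

\emph{Coverage.} Let $g=\out(t,\tZ)$. By Lemma~\ref{lem:exit}, $\psi(g)\notin F_Z$ with probability at least $p$; assume this. Let $i$ be the least level such that the search from $t$ visits $U_i$ while still in $\tZ$. We count $t$ itself as visited, so $1\le i\le L$. Let $v$ be the first visited vertex of $U_i$. Then $v\in\tZ$ and $v\notin U_{i-1}$.

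If $v=t$, then $T^v$ serves $(t,Z)$. Otherwise, by (S2), the $(\tZ-U_i)$-route of $t$ ends at $v$. By Lemma~\ref{lem:route}(a) it equals the $\overline{U_i}$-route. Thus $\reg(t,\overline{U_i})\subseteq\tZ$, and again $T^v$ serves $(t,Z)$.

By the choice of $i$ we have $\out(t,\tZ-U_{i-1})=g$. Lemma~\ref{lem:route}(b) then gives $\out(v,\tZ-U_{i-1})=g$. So in the search from $v$ we have $g=g_j=\out(v,\tZ)$ for some $j\le q$. Since $A_j\subseteq Z$, we have $\rho(A_j)\le\ell$, and $j$ lies in one of the intervals. The junction tree of that interval has $Z$ in its scope, and it feeds $Z$ by Lemma~\ref{lem:links}.
\end{proof}

\section{An LP for Connectivity Augmentation}\label{sec:lp}

Our LP records the expected contents of the collection in Theorem~\ref{thm:embed}. For a junction $\theta$ at $z$, the variable $x_\theta$ counts the uses of $\theta$. The variables $\lambda_{\theta,P}$ and $\mu_{\theta,T}$ count the uses that include the link $P$ or the $z$-tree $T$. For $Z\in\cZ_\theta$, the variable $a_{\theta,Z}$ counts the uses that feed $Z$. For a demand $d=(t,Z)$ with $Z\in\cZ_\theta$, the variable $y_{\theta,d}$ counts those that also serve $d$. All variables are non-negative. Only a cheapest tree for each set of served demands matters, so the LP is effectively finite.
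\begin{align}
\min\quad&\sum_\theta\Big(c_\theta x_\theta+\sum_Pc(P)\lambda_{\theta,P}+\sum_Tc(T)\mu_{\theta,T}\Big)\notag\\
\text{s.t.}\quad
&\sum_{\theta:\,Z\in\cZ_\theta}y_{\theta,d}\ge p&&\forall d=(t,Z)\in\cD,\label{lp:cov}\\
&y_{\theta,d}\le a_{\theta,Z}\le x_\theta&&\forall\theta,\ d=(t,Z),\ Z\in\cZ_\theta,\label{lp:chain}\\
&y_{\theta,d}\le\sum_{T\text{ serves }d}\mu_{\theta,T}&&\forall\theta,\ d=(t,Z),\ Z\in\cZ_\theta,\label{lp:tree}\\
&a_{\theta,Z}\le\sum_{P\text{ feeds }Z}\lambda_{\theta,P}&&\forall\theta,\ Z\in\cZ_\theta,\label{lp:link}\\
&\sum_{\theta:\,Z\in\cZ_\theta}(x_\theta-a_{\theta,Z})\le3k^2L&&\forall Z\in\cZ,\label{lp:miss}\\
&\sum_\theta x_\theta\le3khL.\notag
\end{align}
Taking expectations in Theorem~\ref{thm:embed} gives a feasible solution that uses only small trees and costs $O(k^4L)\cdot\opt$.

The LP has $n^{O(k)}$ constraints, but too many tree variables to list. Given non-negative weights $w$ on the demands, let $w(T)$ be the total weight served by $T$. A \emph{$\gamma$-oracle} takes $z$ and $w$, and returns a $z$-tree $T$ with $c(T)/w(T)\le\gamma\cdot c(T')/w(T')$ for every small $z$-tree $T'$ of positive weight. We use it for approximate separation in the standard way \cite{CV02}.

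\begin{lemma}\label{lem:solve}
With $n^{O(k)}$ time and calls to a $\gamma$-oracle, one can find a feasible LP solution of cost $O(\gamma k^4L)\cdot\opt$.
\end{lemma}
\begin{proof}
Let $w_{\theta,d}$ be the dual variables of \eqref{lp:tree}. The dual constraint of $\mu_{\theta,T}$ is $w_\theta(T)\le c(T)$, and all other dual constraints can be listed. Run the ellipsoid method on the dual, with the added constraint that its objective is at least $\tau$. At each step, check the listed constraints and, for every $\theta$, the tree returned by the oracle.

Suppose that a point passes all checks. Then $w_\theta(T')\le\gamma c(T')$ for all small $T'$. So the point is dual feasible for the LP restricted to small trees, with tree costs multiplied by $\gamma$. By weak duality, $\tau\le\tau^*$ for some $\tau^*=O(\gamma k^4L)\cdot\opt$.

Thus for $\tau>\tau^*$ the method reports infeasibility after generating $n^{O(k)}$ trees. The dual restricted to these trees contains the origin and has value below $\tau$. So the primal restricted to them is feasible with value below $\tau$. We try $\tau=1,2,4,\dots$ until this happens, and then solve the restricted primal.
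\end{proof}

\section{Approximation Algorithm: Rounding at Few Scales}\label{sec:algo}

A demand needs both a link and a tree at the same junction. Sampling the two independently multiplies two probabilities that may be small. To compensate, at scale $j$ we open a junction $2^j$ times less often, and we sample its links and trees $2^j$ times more often. Put
\[
J=\lceil\log_2(6k^2L/p)\rceil=O(k^2+\log\log h),\qquad R=10\ln(4|\cD|)/p=2^{O(k^2)}\log n .
\]
If $\cD=\emptyset$ there is nothing to do. Otherwise we run Algorithm~\ref{alg}, in which all random choices are independent.

\begin{algorithm}[h]
\caption{Raise the connectivity from $\ell$ to $\ell+1$}\label{alg}
\begin{algorithmic}[1]
\STATE Compute an LP solution by Lemma~\ref{lem:solve}.
\FOR{each junction $\theta$ with $x_\theta>0$ and each $j=0,\dots,J$}
\STATE Draw a number of \emph{openings} from the Poisson distribution with mean $R\,x_\theta2^{-j}$.
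\FOR{each opening}
\STATE Buy the stem of $\theta$.
\STATE Buy each link $P$ with probability $\min\{1,2^j\lambda_{\theta,P}/x_\theta\}$.
\STATE Buy the image of each tree $T$ with probability $\min\{1,2^j\mu_{\theta,T}/x_\theta\}$.
\ENDFOR
\ENDFOR
\RETURN $H_0$ together with all bought edges.
\end{algorithmic}
\end{algorithm}

We construct the oracle in Section~\ref{sec:oracle} and analyze the rounding in Section~\ref{sec:analysis}.

\subsection{Constructing the Oracle}\label{sec:oracle}

We use three known results about directed graphs on $N$ vertices. The \emph{density} of an arborescence is its cost divided by the number of terminals it contains.
\begin{enumerate}
\item[(K1)] \emph{Height reduction} \cite{Z97,HRZ01}. Let an arborescence contain at most $h$ specified vertices. Its metric closure has an arborescence of depth at most $D$, with the same root, that contains them and costs at most $O(Dh^{1/D})$ times as much.
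\item[(K2)] \emph{Recursive greedy} \cite{CCC99}. In time $N^{O(D)}$ one can find a rooted arborescence whose density is at most $O(D)$ times that of every rooted arborescence of depth at most $D+1$ in the metric closure.
\item[(K3)] \emph{Submodular tree orienteering} \cite[Theorem 1.1]{GN20}. Consider an integral asymmetric metric, a root, a budget $\beta$, and a polynomially bounded monotone submodular function on the vertex sets. The maximum value of a rooted arborescence of cost at most $\beta$ can be approximated within $O(\log q/\log\log q)$ in time $(N\log\beta)^{O(\log^{1+\eps}q)}$. Here $q$ is the number of vertices of an optimal arborescence.
\end{enumerate}

\begin{lemma}\label{lem:oracle}
There is a $\gamma$-oracle with $\gamma=O(\log h/\log\log h)$ that runs in time $n^{O(k\log^{1+\eps}h)}$. For every $D\in[\log_2h]$ there is one with $\gamma=O(D^2h^{1/D})$ that runs in time $n^{O(kD)}$.
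\end{lemma}
\begin{proof}
Let $T'$ be a small $z$-tree that minimizes $c(T')/w(T')$. Guess the largest weight $w^*$ of a demand that it serves. Discard heavier demands, and round the other weights down to multiples of $w^*/(2|\cD|)$. This loses a factor $2$, so we may assume that the weights are integers of size $n^{O(k)}$.

Define a \emph{state graph} with vertices $(v,\cZ(A))$ for $v\in V$ and $A\subseteq V$. By Lemma~\ref{lem:rep} it has $n^{O(k)}$ vertices. For each edge $uv$ of $G$, it has an edge of the same cost from $(u,\cZ(A))$ to $(v,\cZ(A)\cap\cZ(\{v\}))$. Its root is $(z,\cZ(\{z\}))$. So the second coordinate lists the demand sets that contain the whole walk so far. Say that the vertex $(t,\cZ(A))$ serves $(t,Z)$ if $Z\in\cZ(A)$.

A rooted arborescence of the state graph is a $z$-tree, and it serves exactly the demands served by its vertices. Conversely, $T'$ lifts to the state graph. Its image contains a rooted arborescence of cost at most $c(T')$ in which at most $h$ specified vertices serve all the demands served by $T'$.

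For the second oracle, represent each demand $d$ by $w_d$ new terminals, with free edges from all vertices that serve $d$. By (K1), the metric closure has an arborescence of depth at most $D+1$ and density $O(Dh^{1/D})c(T')/w(T')$. Now apply (K2).

For the first oracle, the served weight is a monotone submodular function of the vertex set. If $c(T')=0$, take all vertices reachable at zero cost. Otherwise guess $\kappa$ with $c(T')\le\kappa\le2c(T')$. In the metric closure, replace each distance $s$ by $1+\lfloor2hs/\kappa\rfloor$, which preserves the triangle inequality, and set $\beta=4h$. After shortcutting, the lifted arborescence has at most $2h$ edges, so it fits the budget. Every arborescence that fits the budget has at most $4h$ edges and original cost at most $2\kappa$. Now apply (K3).
\end{proof}

\subsection{Analysis}\label{sec:analysis}

\begin{lemma}\label{lem:cost}
The expected cost of the edges bought by Algorithm~\ref{alg} is at most $2^{O(k^2)}\gamma\log h\log\log h\log n\cdot\opt$.
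\end{lemma}
\begin{proof}
At one scale, the stem of $\theta$, a link $P$ and a tree $T$ are bought at most $Rx_\theta$, $R\lambda_{\theta,P}$ and $R\mu_{\theta,T}$ times in expectation. So the expected cost is at most $R(J+1)$ times the cost of the LP solution. The claim follows from Lemma~\ref{lem:solve}.
\end{proof}

\begin{lemma}\label{lem:feasible}
With probability at least $3/4$, the output of Algorithm~\ref{alg} satisfies every demand.
\end{lemma}
\begin{proof}
Fix $d=(t,Z)$, and consider the junctions with $Z\in\cZ_\theta$. Call $\theta$ \emph{bad} if $a_{\theta,Z}\le2^{-J-1}x_\theta$, and \emph{good} otherwise. A bad junction has $y_{\theta,d}\le a_{\theta,Z}\le2^{-J}(x_\theta-a_{\theta,Z})$. By \eqref{lp:miss} and the choice of $J$, the bad junctions contribute at most $p/2$ to \eqref{lp:cov}. So the good ones contribute at least $p/2$.

For a good $\theta$, choose $j\in\{0,\dots,J\}$ with $1/2<2^ja_{\theta,Z}/x_\theta\le1$. Consider one opening of $\theta$ at scale $j$. By \eqref{lp:link}, it buys a link that feeds $Z$ with probability at least $1-\exp(-1/2)$. Let $s=2^jy_{\theta,d}/x_\theta$, which is at most $1$ by \eqref{lp:chain}. By \eqref{lp:tree}, the opening independently buys a tree that serves $d$ with probability at least $1-\exp(-s)\ge(1-\exp(-1))s$. Both happen with probability at least $s/5$, and then $d$ is satisfied.

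The total number of such successful openings is Poisson, with mean at least
\[
\sum_{\theta\text{ good}}\frac{R\,y_{\theta,d}}{5}\ \ge\ \frac{Rp}{10}\ =\ \ln(4|\cD|).
\]
So $d$ is unsatisfied with probability at most $1/(4|\cD|)$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:feasible} and Markov's inequality, with probability at least $1/2$ a run is feasible and costs at most four times the bound of Lemma~\ref{lem:cost}. We make $O(\log n)$ runs and keep the cheapest feasible one. We do this for $\ell=0,\dots,k-1$, starting from the graph with no edges. With high probability we obtain a solution of $k$-DST with ratio
\begin{equation}\label{eq:ratio}
2^{O(k^2)}\,\gamma\,\log h\log\log h\log n .
\end{equation}
The two oracles of Lemma~\ref{lem:oracle} give (i) and (ii).
\end{proof}

\section{Conclusions}

For every constant $k$, the problem $k$-DST can be approximated as well as DST, up to polylogarithmic factors and a polynomial increase in the size of the instance. We have not determined the optimal ratio, and two gaps remain. For constant $k$, Theorem~\ref{thm:main}(i) exceeds the lower bound inherited from DST by a factor $O(\log n\log\log h)$. The dependence on $k$ is $2^{O(k^2)}$, while the known hardness in terms of $k$ is $2^{\Omega(k)}$. The quadratic exponent comes only from Lemma~\ref{lem:color}.

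Grandoni and Laekhanukit \cite{GL17} proposed to approach $k\ge3$ by decomposing a solution into $f(k)\cdot\mathrm{polylog}(n)$ rooted trees, so that for each terminal and any $k-1$ failures some tree path survives. Theorem~\ref{thm:embed} avoids the need for such a decomposition, but it does not decide whether one exists.

\appendix

\section{A Reduction from $k$-DST to DST}

\begin{proof}[Proof of Theorem~\ref{thm:blackbox}]
By \eqref{eq:ratio}, it suffices to build an oracle with $\gamma=O(\alpha(N)\log N)$ for some $N=n^{O(k)}$. Take the state graph, the integer weights and the tree $T'$ from the proof of Lemma~\ref{lem:oracle}. Represent each demand $d$ by $w_d$ tokens. Let $N\geq4$ bound the number of states plus the number of tokens.

Guess $s=w(T')$, and assign the tokens independently and uniformly to $m=\lceil s/(3\ln N)\rceil$ groups. For each group add one terminal, with free edges from all states that serve one of its tokens. If $m=1$, then $T'$ serves a token of the only group. Otherwise $s/m\ge1.5\ln N$, so $T'$ misses some group with probability at most $mN^{-1.5}\le1/2$.

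If $T'$ misses no group, the DST algorithm returns a tree of cost at most $\alpha(N)c(T')$ that serves at least $m$ tokens. Its ratio of cost to weight is at most $3\alpha(N)\ln N\cdot c(T')/w(T')$. We repeat the experiment and keep the best tree, so that all oracle calls succeed with high probability.
\end{proof}

\section{Vertex-Connectivity and $k$-DSS}

\begin{proof}[Proof of Corollary~\ref{cor:variants}]
Both reductions are standard; see \cite{GL17}. For vertex-connectivity, replace each vertex $v$ by a free edge $v^{in}v^{out}$ and each edge $uv$ by $u^{out}v^{in}$. Use the root $r^{out}$ and the terminals $t^{in}$ for $t\in S$.

For $k$-DSS, choose any terminal as the root, and solve $k$-DST in $G$ and in its reverse. Each of the two optima is at most the optimum of $k$-DSS. In the union of the two solutions, after any $k-1$ edges are deleted, every terminal still reaches the root and is reached from it. So the union is feasible, and the ratio at most doubles.
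\end{proof}

\end{document}
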